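\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Non-collapsed Einstein metrics of cohomogeneity two\\ with unbounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
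In every dimension $n\geq 7$ we construct closed simply connected Einstein manifolds with $\Ric=(n-1)g$, with volume bounded away from zero, and with arbitrarily large second Betti number. Their blow-up limits are complete Ricci-flat manifolds of Euclidean volume growth and infinite topological type. By the work of Cheeger and Naber, neither phenomenon occurs in dimension four. The metrics are obtained by inserting a periodic row of Schwarzschild bubbles into a degenerating sequence of cohomogeneity one metrics.
\end{abstract}

\tableofcontents

\section{Introduction}
We call a Riemannian metric $g$ \emph{Einstein}, with constant $\Lambda$, when $\Ric(g)=\Lambda g$. Many of the known solutions have cohomogeneity one, so that the equation is a system of ODEs. In this way B\"ohm \cite{B98,B99} found infinite sequences of Einstein metrics on closed manifolds and complete Ricci-flat metrics on vector bundles. Chi \cite{Chi} found continuous families of Ricci-flat metrics with generic holonomy, by letting the Hopf circle of the principal orbit vary independently of the other directions. The topology of such examples is determined by the group diagram and is always finite.

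This article asks how much topology an Einstein manifold can have when it does not collapse. In dimension four the answer was given by Cheeger and Naber \cite{CN}. Closed manifolds with bounded Ricci curvature, bounded diameter and a lower volume bound fall into finitely many diffeomorphism types, and complete Ricci-flat manifolds of Euclidean volume growth have finite topological type. Diffeomorphism finiteness holds in all dimensions under an additional $L^{n/2}$ curvature bound \cite{AC}. If one assumes only $\Ric>0$, both statements fail, by examples of Perelman \cite{Per} and Menguy \cite{Men}.

Einstein manifolds with large topology do exist. Closed examples with arbitrary $b_2$ are known in dimension seven \cite{BGMR}, and infinitely many topological types were recently obtained in dimension four \cite{Ozu,CS}, where they must collapse. Complete Ricci-flat manifolds of infinite topological type were constructed in \cite{AKL,KRWY}, with less than Euclidean volume growth. To our knowledge it has been open whether the two statements of Cheeger and Naber hold for Einstein manifolds of higher dimension. We show that both are false.

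\begin{theorem}\label{closed}
For every $n\geq7$ there are a constant $v>0$ and closed simply connected $n$-manifolds $(M_j,g_j)$ such that
$$\Ric(g_j)=(n-1)g_j,\qquad \Vol(M_j,g_j)\geq v,\qquad b_2(M_j)\to\infty.$$
\end{theorem}

The diameters are at most $\pi$ by Myers' theorem.

\begin{theorem}\label{open}
For every $n\geq 7$ there is a complete simply connected Ricci-flat $n$-manifold with bounded curvature, Euclidean volume growth and $b_2=\infty$. In particular, it has infinite topological type. For $7\leq n\leq10$ its holonomy group is $SO(n)$.
\end{theorem}

\begin{definition}
A complete $n$-manifold has \emph{Euclidean volume growth} if $\Vol\, B(x,s)\geq vs^n$ for some $v>0$ and all $s>0$. It has \emph{finite topological type} if it is homeomorphic to the interior of a compact manifold with boundary.
\end{definition}

We prove the theorems for $7\leq n\leq 10$. Products with round spheres, respectively Euclidean spaces, then give all higher dimensions. Dimensions five and six remain open. The content of the theorems is that the metrics are both complete and exactly Einstein; we claim nothing new about incomplete balls or about metrics with merely bounded Ricci curvature.

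The construction has three scales. At the largest scale the space is the spherical join of a circle with $\Sp^{n-5}\times\Sp^3$, which is Einstein and singular along the circle. At the middle scale the singularity is smoothed by B\"ohm's Ricci-flat metric on $\R^{n-4}\times\Sp^3$, so that the circle becomes very long. We then divide $\Sp^3$ by a cyclic group $\Z_k$ acting along the Hopf fibres. At the smallest scale, the resulting short circles are filled in by Schwarzschild metrics at $N$ equally spaced points of the long circle. Each of these surgeries raises $b_2$ by one. The main point is that $k$ can be fixed while $N\to\infty$, so the volume does not tend to zero.

Several ingredients come from earlier work. Topology is placed along a singular circle in \cite{Per}. The use of the oscillation of B\"ohm's metric to close up an Einstein metric goes back to \cite{B98}; see \cite{Sif} for a recent version with three warping functions. Filling a short circle with a Schwarzschild metric is Witten's ``bubble of nothing'' \cite{Wit}, and periodic rows of black holes on flat backgrounds appear in \cite{Mye,KN,KRWY}. Our analysis of the Schwarzschild metric uses the gauge of Regge and Wheeler \cite{RW}, as extended to higher dimensions in \cite{KI}.

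In Section \ref{equation} we describe the model metrics, and in Section \ref{linearization} we determine the kernel of the linearized equation on each of them. In Section \ref{background} we build the cohomogeneity one background and prove a uniform linear estimate on it. Section \ref{compact} carries out the surgery and proves Theorem \ref{closed}. Theorem \ref{open} is proved in Section \ref{limit}.

\section{Einstein Equation}\label{equation}
Throughout, $7\leq n\leq 10$ and
$$p=n-5,\qquad d=p+1,\qquad m=p+3,\qquad a=\frac{m-1}{2},\qquad \nu=\sqrt{2(m-1)-a^2}.$$
Thus $d\geq3$, $2\leq a\leq\frac72$ and $\nu>0$. We fix a H\"older exponent $\alpha\in(0,1)$. An estimate for a model or approximate metric written with $O(\cdot)$ also holds for all derivatives, each derivative costing one inverse power of the radial variable.

\subsection{The linearized operator}
On functions we write $\Delta=-\nabla^*\nabla$. Let $\Delta_L$ be the Lichnerowicz Laplacian and let $\beta(h)=\delta h+\frac12d\,\tr h$ be the Bianchi operator. The linearization of the Ricci tensor at any metric is \cite[Theorem 1.174]{Bes}
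\begin{equation}\label{ricprime}
\Ric'(h)=\tfrac12\Delta_Lh-\delta^*\beta(h).
\end{equation}
Given a constant $\Lambda$, put $L=\Delta_L-2\Lambda$. If $\Ric(g)=\Lambda g$, then $L=\nabla^*\nabla-2\Ro$. For our model metrics the curvature operator is diagonal in an orthonormal frame, with sectional curvatures $K_{ij}$, and
$$(\Ro h)_{ii}=\sum_{j\neq i}K_{ij}h_{jj},\qquad (\Ro h)_{ij}=-K_{ij}h_{ij}\quad(i\neq j).$$
We often use Kato's inequality $|h|\Delta|h|\geq-\langle\nabla^*\nabla h,h\rangle$.

Suppose that $g$ is complete, non-compact and Ricci-flat, that $Lh=0$, and that $h$ and $\nabla h$ tend to zero at infinity. Then $\tr h$ and $\delta h$ are annihilated by $\nabla^*\nabla$. The maximum principle gives
\begin{equation}\label{TT}
\tr h=0,\qquad \delta h=0,\qquad \Ric'(h)=0.
\end{equation}

\subsection{Three cohomogeneity one solutions}
Let $g_1$ and $g_2$ be the round metrics on $\Sp^p$ and $\Sp^3$ with Einstein constant $m-1$. For functions $u,z,c$ of $t$, set
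$$g[u,z,c]=dt^2+e^{2u}\left(e^{6z/m}g_1+e^{-2pz/m}g_2\right)+c^2dy^2.$$
The Ricci eigenvalues along the two spheres agree exactly when
\begin{equation}\label{zeq}
z''+\left(mu'+\frac{c'}{c}\right)z'=e^{-2u}F(z),\qquad F(z)=(m-1)\left(e^{-6z/m}-e^{2pz/m}\right).
\end{equation}
Note that $F'(0)=-2(m-1)$.

The first solution is $g[\log t,0,1]$. It is the product of a line with the Ricci-flat cone $\mathcal C$ over $g_1+g_2$.

The second is $g_B+dy^2=g[u_B,z_B,1]$, where $g_B$ is B\"ohm's complete Ricci-flat metric on $B=\R^{p+1}\times\Sp^3$, which is asymptotic to $\mathcal C$ \cite{B98,B99}. We scale it so that the singular orbit is the unit $3$-sphere. With $d\tau=e^{-u}dt$, the Ricci-flat equations for $c=1$ reduce to
$$z_{\tau\tau}+(m-1)u_\tau z_\tau=F(z),\qquad u_\tau^2=\frac{pe^{-6z/m}+3e^{2pz/m}}{m}+\frac{3p\,z_\tau^2}{m^2(m-1)}.$$
This is a planar system for $(z,z_\tau)$, and $u_\tau=1+O(z^2+z_\tau^2)$. The origin is a focus with eigenvalues $-a\pm i\nu$, and $g_B$ is a non-constant trajectory converging to it. After a translation of $t$, we therefore have
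\begin{equation}\label{tail}
u_B=\log t+O(t^{-2a}),\qquad z_B=t^{-a}\,\re(A_Bt^{i\nu})+O(t^{-2a})\qquad(t\to\infty)
\end{equation}
with $A_B\in\mathbb C\setminus\{0\}$. The singular orbit lies at some value $t=t_B$.

The third is the join $(Z,g_Z)$, where $g_Z=g[\log\sin t,0,\cos t]$, $0<t\leq\frac\pi2$ and $y\in\R/2\pi\Z$. It is Einstein with constant $n-1$ and smooth at $t=\frac\pi2$. A variation $\zeta$ of $z$ alone solves the linearized Einstein equation on $Z$ exactly when
\begin{equation}\label{kappa}
\zeta''+(m\cot t-\tan t)\zeta'+\frac{2(m-1)}{\sin^2t}\zeta=0.
\end{equation}
Indeed, it changes neither the volume form nor, to first order, the scalar curvature of the orbits, so only \eqref{zeq} is affected. The solutions of \eqref{kappa} that are smooth at $\frac\pi2$ are the multiples of a single real function $\kappa\not\equiv0$. By the Frobenius method,
\begin{equation}\label{kappatail}
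\kappa=t^{-a}\,\re(A_Zt^{i\nu})+O(t^{2-a})\qquad(t\to0),\qquad A_Z\neq0.
\end{equation}

Let $K$ be the group generated by $O(p+1)$ acting on $\Sp^p$, by $U(2)$ and complex conjugation acting on $\Sp^3\subset\mathbb C^2$, and by the translations and reflections of $y$. Write the unit metric on $\Sp^3$ as $\sigma^2+\gamma_2$, where $\sigma$ is the Hopf connection form and $\gamma_2$ is the metric on $\mathbb{CP}^1$. A $K$-invariant symmetric $2$-tensor is a combination of $dt^2$, $dy^2$, $g_1$, $\sigma^2$ and $\gamma_2$ with coefficients depending on $t$. For such a tensor $h$ put
$$\zeta(h)=\frac{1}{2p}\tr_{\Sp^p}h-\frac16\tr_{\Sp^3}h.$$
The variation of $g[u,z,c]$ produced by a variation $\zeta$ of $z$ is $2\zeta T$, where $T=\frac3mg|_{\Sp^p}-\frac pmg|_{\Sp^3}$. We have $\zeta(2\zeta T)=\zeta$, and $\zeta(h)=0$ if and only if $h\perp T$.

\subsection{The Schwarzschild metric}
On $\cS=\R^2\times\Sp^d$ we have the complete Ricci-flat metric
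$$g_\cS=f\,d\psi^2+\frac{dr^2}{f}+r^2\gamma=ds^2+b^2d\psi^2+r^2\gamma,\qquad f=1-r^{1-d},\quad r\geq1.$$
Here $\gamma$ is the unit metric on $\Sp^d$, $\psi$ has period $\frac{4\pi}{d-1}$, and $s$ is the distance from $\{r=1\}$. The sectional curvatures of the plane $\R^2$, of mixed planes, and of planes tangent to $\Sp^d$ are respectively
\begin{equation}\label{curv}
\tfrac{d(d-1)}{2}\,r^{-d-1},\qquad-\tfrac{d-1}{2}\,r^{-d-1},\qquad r^{-d-1}.
\end{equation}
We call a tensor \emph{static} if it is invariant under the translations and reflections of $\psi$.

\section{Linearization}\label{linearization}
\subsection{The cohomogeneity one solutions}
\begin{lemma}\label{ivp}
Let $g=ds^2+f_1^2g_{\Sp^i}+f_2^2g_{\Sp^j}$ be a smooth Ricci-flat metric on $\R^{i+1}\times\Sp^j$, with $i\geq1$ and $j\geq2$. Let $h_*$ be the derivative at $\lambda=1$ of $ds^2+\lambda^2f_1(s/\lambda)^2g_{\Sp^i}+\lambda^2f_2(s/\lambda)^2g_{\Sp^j}$. Every smooth $O(i+1)\times O(j+1)$-invariant solution of $\Ric'(h)=0$ has the form
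$$h=xh_*+\Lie_{\eta\partial_s}g,\qquad x\in\R,\qquad\eta(s)=\frac12\int_0^sh(\partial_s,\partial_s).$$
If $x=0$ and $\tr h=0$, then $h=0$.
\end{lemma}
\begin{proof}
The field $\eta\partial_s$ is smooth. After subtracting $\Lie_{\eta\partial_s}g$ and a multiple of $h_*$, the tensor is given by smooth variations $\phi_1,\phi_2$ of $\log f_1,\log f_2$ with $\phi_2(0)=0$. Smoothness forces $\phi_1(0)=0$. With $H=if_1'/f_1+jf_2'/f_2$, they satisfy
\begin{align*}
\phi_1''+H\phi_1'+\frac{f_1'}{f_1}(i\phi_1'+j\phi_2')+\frac{2(i-1)}{f_1^2}\phi_1&=0,\\
\phi_2''+H\phi_2'+\frac{f_2'}{f_2}(i\phi_1'+j\phi_2')+\frac{2(j-1)}{f_2^2}\phi_2&=0.
\end{align*}
The indicial matrix at order $s^l$ is triangular, with diagonal entries $(l+1)(l+2i-2)$ and $l(l+i-1)$. These are non-zero for $l\geq1$, so $\phi_1,\phi_2$ vanish to infinite order at $0$. The vector $\phi=(\phi_1,\phi_2,s\phi_1',s\phi_2')$ satisfies $|\phi'|\leq C|\phi|/s$ near $0$. Hence $\phi\equiv0$.

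If $x=0$ and $\tr h=0$, then $(f_1^if_2^j\eta)'=0$, so $\eta=0$.
\end{proof}

\begin{lemma}\label{kernels}
Let $h$ be a $K$-invariant solution of $Lh=0$.
\begin{enumerate}
\item On $\mathcal C\times\R$, if $|h|\leq Ct^{-a}$, then $h=2t^{-a}\,\re(At^{i\nu})T$ for some $A\in\mathbb C$.
\item On $Z$, if $|h|\leq Ct^{-a}$, then $h=2x\kappa T$ for some $x\in\R$.
\item On $B\times\R$, if $|h|\leq Ct^{-a}$ for large $t$, then for some $x\in\R$
$$\zeta(h)=t^{-a}\,\re\left(x(a-i\nu)A_Bt^{i\nu}\right)+O(t^{-a-1}),$$
and this expansion may be differentiated once. If $x=0$, then $h=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\mathcal C\times\R$ and on $Z$, a tensor $2\zeta(t)T$ is trace-free and divergence-free. The operator $L$ maps it to a multiple of $T$, and the equation $L(2\zeta T)=0$ is the linearization of \eqref{zeq}. Being formally self-adjoint, $L$ also preserves the invariant tensors orthogonal to $T$. These are spanned by $dt^2$, $dy^2$, $g_1+g_2$ and a trace-free tensor on $\Sp^3$. Let $W$ be the curvature tensor of $g_1+g_2$ minus that of constant curvature one. Then $\mathring W$ annihilates the first three tensors and acts on the fourth by $1-\frac{m-1}{2}<0$.

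(1) Here $\Ro=t^{-2}\mathring W$, so the norm of the part of $h$ orthogonal to $T$ is subharmonic. It is therefore a convex function of $X=t^{-2a}\in(0,\infty)$. It is non-negative and at most $CX^{1/2}$, so it vanishes. The remaining equation is
\begin{equation}\label{euler}
t^2\zeta''+mt\zeta'+2(m-1)\zeta=0,
\end{equation}
whose exponents are $-a\pm i\nu$.

(2) Here $\Ro h=(\tr h)g-h+(\sin t)^{-2}\mathring Wh$. Let $v$ be the norm of the part of $h$ orthogonal to $T$ and $g$. Then
$$\Delta v\geq2v,\qquad\Delta\,\tr h+2(n-1)\tr h=0.$$
On functions of $t$, the Laplacian of $Z$ agrees with that of the round metric $dt^2+\sin^2t\,g_{\Sp^m}+\cos^2t\,dy^2$ on $\Sp^n$. The circle $t=0$ has codimension $2a+2$ and both functions are $O(t^{-a})$. By a cutoff argument, the two relations hold on $\Sp^n$ in the sense of distributions. Integrating the first gives $v=0$. Since $2(n-1)$ is not an eigenvalue of $\Sp^n$, the second gives $\tr h=0$. What remains is \eqref{kappa}.

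(3) The coefficient of $dy^2$ is a decaying harmonic function on $B$, so it vanishes. Thus $h$ is a tensor on $B$, and \eqref{TT} applies. For a Berger metric $\varrho^2(e^{2w}\sigma^2+\gamma_2)$, the difference of the vertical and horizontal Ricci eigenvalues is $4\varrho^{-2}(e^{2w}-1)$. Hence the variation $\dot w$ of $w$ determined by $h$ satisfies $\Delta\dot w=8\varrho^{-2}\dot w$ on $B$, where $\varrho$ is the radius of $\Sp^3$. It decays, so it vanishes. Now Lemma \ref{ivp} applies with $s=t-t_B$ and gives
$$\zeta(h)=\big(\eta-x(t-t_B)\big)z_B'.$$
Since $a>1$, $\eta$ is bounded, and $\eta'=O(t^{-a})$. The claim follows from \eqref{tail} and the last part of Lemma \ref{ivp}.
\end{proof}

\subsection{The Schwarzschild metric}
Let $C^{l,\alpha}_{-\tau}$ be the space of static tensors on $\cS$ for which $r^\tau h$ is uniformly bounded in the scale-invariant $C^{l,\alpha}$ norms on balls of radius comparable to $r$. For large $r$ these balls are taken in the cover that unwraps the $\psi$-circle.

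\begin{proposition}\label{schw}
Let $G\subset O(d+1)$ be a closed subgroup that fixes no non-zero vector. Then $L\colon C^{2,\alpha}_{-1/2}\to C^{0,\alpha}_{-5/2}$ is an isomorphism on $G$-invariant symmetric $2$-tensors. The same holds for $\Delta$ on functions.
\end{proposition}
\begin{proof}
A direct computation gives
\begin{equation}\label{barrier}
-\Delta r^{-\tau}=\tau\left((d-1-\tau)r^{-2}+\tau r^{-d-1}\right)r^{-\tau}.
\end{equation}
For $0<\tau<d-1$, this barrier, Kato's inequality, exhaustion by Dirichlet problems and Schauder estimates show that $\nabla^*\nabla\colon C^{2,\alpha}_{-\tau}\to C^{0,\alpha}_{-\tau-2}$ is an isomorphism. This settles the case of functions. By \eqref{curv}, $\Ro$ is a compact perturbation, so $L$ is Fredholm of index zero, also on $G$-invariant tensors.

Let $\mathcal K$ be the kernel of $L$ on all static tensors in $C^{2,\alpha}_{-1/2}$. It is a finite-dimensional representation of $O(d+1)$. Since $\nabla^*\nabla h=2\Ro h$, its elements are $O(r^{-\tau})$ for every $\tau<d-1$, and they satisfy \eqref{TT}. It suffices to prove that $\mathcal K$ is a sum of copies of the standard representation $\R^{d+1}$.

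\emph{Step 1: reduction to scalar harmonics.} Let $e=d\cdot g_\cS|_{\R^2}-2g_\cS|_{\Sp^d}$. Suppose $h\in\mathcal K$ is pointwise orthogonal to $e$. By \eqref{curv}, $2\langle\Ro h,h\rangle\leq(d-1)r^{-d-1}|h|^2$, so $\Delta|h|\geq-(d-1)r^{-d-1}|h|$. For $1<\tau<d-1$, \eqref{barrier} gives
$$\Delta r^{-\tau}\leq-\tau(d-1)r^{-d-1}r^{-\tau}.$$
Hence $r^\tau|h|$ has no positive maximum. As it tends to zero, $h=0$.

Thus $h\mapsto\langle h,e\rangle$ embeds $\mathcal K$ equivariantly into the functions on $\cS$. Every irreducible summand of $\mathcal K$ is therefore isomorphic to the space of spherical harmonics of some degree $l$. We exclude $l=0$ and $l\geq2$.

\emph{Step 2: $l=0$.} Apply Lemma \ref{ivp} with $i=1$. The function $\eta$ is bounded. The variation of $\log b$ given by $h$ is $x(1-sb'/b)+\eta b'/b$, which tends to $x$ at infinity. Since $h$ decays, $x=0$, and so $h=0$.

\emph{Step 3: $l\geq2$.} Let $Y$ be a spherical harmonic of degree $l$, with eigenvalue $\lambda=l(l+d-1)>d$. By the standard decomposition of tensors on $\Sp^d$, the element of the summand that corresponds to $Y$ is
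$$h=2Y\left(\mu_0b^2d\psi^2+\mu_1ds^2+\mu_2r^2\gamma\right)+\mu_3(ds\otimes dY+dY\otimes ds)+2\mu_4\nabla_\gamma^2Y,$$
where the $\mu_i$ are functions of $s$. The vector field $\xi$ dual to
$$\left(\mu_3-\mu_4'+2\mu_4r'/r\right)Y\,ds+\mu_4\,dY$$
is smooth on $\cS$ and is $O(r^{1-\tau})$. The tensor $\tilde h=h-\Lie_\xi g_\cS$ has the same form with $\mu_3=\mu_4=0$. It is smooth, is $O(r^{-\tau})$, and satisfies $\Ric'(\tilde h)=0$. From now on $\mu_0,\mu_1,\mu_2$ are the coefficients of $\tilde h$. Put
$$P=\frac{b'}{(d-1)b}>0,\qquad H=\frac{r'}{r}+P,\qquad\omega=\mu_0+(d-1)\mu_2.$$
Then $H^2=P^2+r^{-2}$. We linearize three of the Ricci-flat equations: the trace-free part along $\Sp^d$, and the contracted Codazzi and Gauss equations of the level sets of $s$. They give, respectively,
\begin{align*}
0&=\mu_0+\mu_1+(d-2)\mu_2,\\
\omega'&=(H-dP)\mu_0+(d-1)H\mu_1,\\
dH\omega'-dP\mu_0'&=r^{-2}\big(d(d-1)(\mu_1-\mu_2)+\lambda\omega\big).
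\end{align*}
The first equation says that $\mu_1-\mu_2=-\omega$ and $(d-1)\mu_1=-\mu_0-(d-2)\omega$. The other two then become
$$\omega'+(d-2)H\omega=-dP\mu_0,\qquad\mu_0'+dH\mu_0=-\left((d-2)P+\frac{\lambda-d}{dPr^2}\right)\omega.$$
Let $J=rb^{1/(d-1)}$, so that $J'=HJ$. The functions $U=J^{d-2}\omega$ and $V=J^d\mu_0$ satisfy
$$U'=-c_1V,\qquad V'=-c_2U,\qquad c_1,c_2>0\quad\text{on }(0,\infty).$$
Hence $(UV)'=-c_1V^2-c_2U^2$, and $UV$ vanishes at $s=0$. If $(U,V)\not\equiv0$, then $UV<0$ for large $s$, and $U^2$ is positive and increasing there. But $U=O(r^{d-2-\tau})$ tends to zero, since we may take $\tau>d-2$.

Therefore $\tilde h=0$ and $h=\Lie_\xi g_\cS$. Now $\beta(h)=0$ means $\nabla^*\nabla\xi=0$. As $\xi$ decays, $\xi=0$ and $h=0$.
\end{proof}

\section{Cohomogeneity One Background}\label{background}
Put $\mu=|A_B/A_Z|$, and let $R$ range over the unbounded sequence of positive numbers with
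\begin{equation}\label{phase}
\mu A_ZR^{-i\nu}=A_B.
\end{equation}
Let $\Lambda=(n-1)R^{-2}$. For large $R$ we define a metric $\bar g=g[u,z,c]$, with $t_B\leq t\leq\frac\pi2R$ and $y\in\R/2\pi R\Z$, by
$$(u,z,c)=\begin{cases}(u_B,z_B,1)&\text{if }t\leq R^{1/4},\\[2pt]
\big(\log(R\sin\frac tR),\ \mu R^{-a}\kappa(\frac tR),\ \cos\frac tR\big)&\text{if }t\geq2R^{1/4}.\end{cases}$$
In between we interpolate the three functions with a cutoff in $t/R^{1/4}$. This is a smooth $K$-invariant metric on $X=\Sp^{d+1}\times\Sp^3$. As $R\to\infty$, $\bar g$ converges locally to $g_B+dy^2$, and $R^{-2}\bar g$ converges locally to $g_Z$.

Choose a smooth $K$-invariant function $\rho\geq1$ that equals $1$ for $t\leq t_B+1$, is comparable to $t$ for large $t$, and has $|\nabla\rho|+|\nabla^2\rho|\leq C$. The metric $\bar g$ has bounded geometry at scale $\rho$, uniformly in $R$. Let $|f|_\alpha(x)$ be the $C^{0,\alpha}$ norm of $f$ on the unit ball about $x$, and define
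$$\|h\|_\cX=\sup\rho^a\left(|h|+\rho|\nabla h|+\rho^2|\nabla^2h|_\alpha\right),\qquad\|f\|_\cY=\sup\rho^{a+3}|f|_\alpha.$$

\begin{lemma}\label{error1}
$\|\Ric(\bar g)-\Lambda\bar g\|_\cY\to0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
For $t\leq R^{1/4}$ the error is $-\Lambda\bar g$. For $t\geq2R^{1/4}$ it is $O(t^{-2a-2})$, because $\kappa$ solves the linearized equation. In between, the two triples differ by $O(t^{-2a}+t^2R^{-2})$, by \eqref{tail}, \eqref{kappatail} and \eqref{phase}. So the error there is $O(t^{-2a-2}+R^{-2})$. The norm is therefore at most $C(R^{(a+3)/4-2}+R^{(1-a)/4})$.
\end{proof}

Let $K_N\subset K$ be the subgroup obtained by allowing only the translations of $y$ by multiples of $2\pi R/N$, together with $y\mapsto-y$.

\begin{proposition}\label{outer}
There are constants $\ell,C>0$ with the following property. If $R$ is large and satisfies \eqref{phase}, and $N=\lceil2\pi R/\ell\rceil$, then every $K_N$-invariant $h\in C^{2,\alpha}$ satisfies
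$$\|h\|_\cX\leq C\|Lh\|_\cY.$$
In particular, the self-adjoint elliptic operator $L$ is invertible on $K_N$-invariant tensors.
\end{proposition}
\begin{proof}
Averaging over the translations of $y$ commutes with $L$ and is bounded in both norms. So we may treat tensors of average zero and $K$-invariant tensors separately. Put $f=Lh$.

\emph{Step 1: $h$ has average zero.} The Killing field $V=R\partial_y$ has period $2\pi$ and satisfies $|V|\leq R$ and $|\nabla V|\leq C$. Let $\|\cdot\|_o$ denote the root mean square over an orbit of $V$, and put $v=\|h\|_o$. On the zero set of $V$ we have $v=0$, since $N>2$. Elsewhere, Wirtinger's inequality gives
$$Nv\leq\|\Lie_Vh\|_o\leq R\,\|\nabla_{V/|V|}h\|_o+Cv.$$
Thus $\|\nabla_{V/|V|}h\|_o\geq(\pi/\ell)v$ for large $R$. The gradient of $v$ is orthogonal to $V$, so $|\nabla v|^2\leq\|\nabla h\|_o^2-\|\nabla_{V/|V|}h\|_o^2$. Averaging the Bochner formula for $|h|^2$, we find that where $v>0$,
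$$\Delta v\geq\left(\pi^2\ell^{-2}-C\right)v-\|f\|_o.$$
Here $C$ depends only on the curvature bound. At a positive maximum of $\rho^{a+3}v$ we also have $\Delta v\leq Cv$. Fixing $\ell$ small, we obtain $v\leq C\rho^{-a-3}\|f\|_\cY$.

Along each orbit $h$ is periodic, with a period of length at most $\ell$. So the bound on $v$ controls the $L^2$ norm of $h$ on unit balls. Interior estimates then bound its $C^{2,\alpha}$ norm on unit balls by $C\rho^{-a-3}\|f\|_\cY$, which is more than we need.

\emph{Step 2: $h$ is $K$-invariant.} The scale-invariant H\"older norm of $f$ on balls of radius comparable to $\rho$ is at most $C\rho^{\alpha-a-3}\|f\|_\cY$. By Schauder estimates at scale $\rho$, it is enough to prove
$$\sup\rho^a|h|\leq C\sup\rho^{a+3}|Lh|.$$
Suppose this fails. Then there are $R_j\to\infty$ and $h_j$ with $\sup\rho^a|h_j|=1$ and $\sup\rho^{a+3}|Lh_j|\to0$. Elliptic estimates at scale $\rho$ give $|\nabla h_j|\leq C\rho^{-a-1}$ and local $C^1$ compactness. Along a subsequence, $h_j$ converges to a tensor $h_B$ on $B\times\R$. Likewise $R_j^{a-2}h_j$, regarded on $(X,R_j^{-2}\bar g)$, converges to a tensor $h_Z$ on $Z$. These limits satisfy the hypotheses of Lemma \ref{kernels}(3) and (2). Call the corresponding real constants $x_B$ and $x_Z$.

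We compare $x_B$ and $x_Z$ across the neck. Let $\zeta_j=\zeta(h_j)$, and define $A_j(t)\in\mathbb C$ by
$$(\zeta_j,\,t\zeta_j')=t^{-a}\,\re\left(A_j(t)\,t^{i\nu}\,(1,\,-a+i\nu)\right).$$
Fix a large $t_0$. For $t_0\leq t\leq R_j$, the metric $\bar g$ differs from that of $\mathcal C\times\R$ by $O(t^{-a}+t^2R_j^{-2})$. On invariant tensors, $L$ is an ordinary differential operator with leading term $-\partial_t^2$. Hence $\zeta_j$ solves \eqref{euler} up to an error of size at most $Ct^{-a}(t^{-1}+t^2R_j^{-2})$. Variation of constants gives $t|A_j'|\leq C(t^{-1}+t^2R_j^{-2})$, and therefore
\begin{equation}\label{amplitude}
|A_j(t_1)-A_j(t_2)|\leq C\left(t_1^{-1}+t_2^2R_j^{-2}\right),\qquad t_0\leq t_1\leq t_2\leq R_j.
\end{equation}
Take $t_2=\theta R_j$. Let first $j\to\infty$, and then $t_1\to\infty$ and $\theta\to0$. By \eqref{phase}, we get
$$x_B(a-i\nu)A_B=x_ZA_ZR_j^{-i\nu}=x_Z\mu^{-1}A_B.$$
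Since $a-i\nu$ is not real, $x_B=x_Z=0$. So $h_B=0$ and $h_Z=0$. By \eqref{amplitude}, also $A_j(t_j)\to0$ whenever $t_j\to\infty$ and $t_j/R_j\to0$.

Let $t_j$ be a point where $\rho^a|h_j|=1$. As $h_B$ and $h_Z$ vanish, $t_j\to\infty$ and $t_j/R_j\to0$. Rescaling by $t_j$, we obtain a non-zero limit on $\mathcal C\times\R$ as in Lemma \ref{kernels}(1), with $A=0$. This is a contradiction.
\end{proof}

\section{Compact Einstein Metrics}\label{compact}
From now on $\ell$ is fixed and $R,N$ are as in Proposition \ref{outer}. Constants $C$ depend neither on $R$ nor on the integer $k$ introduced below.

\subsection{Surgery}
Consider the $N$ points of $\Sp^{d+1}$ with $t=t_B$ and $y\in(2\pi R/N)\Z$. Let $\Sigma\subset X$ be the union of the copies of $\Sp^3$ over them. Near each of them $\bar g=g_B+dy^2$ is a warped product with fibre $\Sp^3$. Let $x\in\R^{d+1}$ be normal coordinates on its base, and $r=|x|$. On disjoint tubes $r\leq r_0$, with $r_0$ small and independent of $R$, we have $\rho=1$ and
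$$\bar g=|dx|^2+\sigma^2+\gamma_2+O(r^2).$$
The stabilizer of a tube in $K_N$ acts on $x$ through $G=O(p+1)\times O(1)$, which fixes no non-zero vector.

Let $\Z_k$ be the cyclic subgroup of order $k$ in the centre of $U(2)$. It acts freely on $X$ and is normal in $K_N$. The Hopf circles of the unit $\Sp^3/\Z_k$ have length $2\pi/k$. Put $\eps=\frac{d-1}{2k}$, so that this length equals $\frac{4\pi\eps}{d-1}$. Then
$$g_{\mathrm{in}}=f(r/\eps)\,\sigma^2+\frac{dr^2}{f(r/\eps)}+r^2\gamma+\gamma_2,\qquad r\geq\eps,$$
with $f$ as in the definition of $g_\cS$, is a smooth metric on the bundle over $\mathbb{CP}^1$ with fibre $(\cS,\eps^2g_\cS)$ associated with $\Sp^3/\Z_k$. The part $r\leq r_0$ is $\Sp^d\times E_k$, where $E_k$ is the disc bundle over $\Sp^2$ with boundary $\Sp^3/\Z_k$.

Let $M$ be obtained from $X/\Z_k$ by replacing each of the $N$ tubes with a copy of $\Sp^d\times E_k$. Let $\chi$ be a cutoff function of $r/\sqrt\eps$ that equals $1$ for $r\leq\sqrt\eps$ and $0$ for $r\geq2\sqrt\eps$. For large $k$,
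$$g=\chi g_{\mathrm{in}}+(1-\chi)\bar g$$
is a $K_N$-invariant metric on $M$. The action has cohomogeneity two.

\begin{lemma}\label{topology}
$M$ is simply connected and $b_2(M)=N$.
\end{lemma}
\begin{proof}
Let $D$ be $\Sp^{d+1}$ with $N$ discs removed. Then $M$ is the union of $D\times\Sp^3/\Z_k$ and $N$ copies of $\Sp^d\times E_k$. The fundamental group $\Z_k$ of the first piece is killed by any of the others. Since $d\geq3$, the spaces $D\times\Sp^3/\Z_k$ and $\Sp^d\times\Sp^3/\Z_k$ have no rational homology in degrees $1$ and $2$. As $b_2(\Sp^d\times E_k)=1$, the Mayer--Vietoris sequence gives the result.
\end{proof}

Set $r=r_0$ outside the tubes, so that $r\geq\eps$ on $M$. Now let $|f|_\alpha(x)$ denote the scale-invariant $C^{0,\alpha}$ norm on a ball about $x$ whose radius is a small fixed multiple of $r(x)$. Where $r\geq2\eps$ we take this ball in a local cover that unwraps the Hopf circle. On these balls $r^{-2}g$ has uniformly bounded geometry, and the curvature of $g$ is at most $C(r\rho)^{-2}$. Define
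\begin{equation}\label{norms}
\begin{split}
\|h\|_{\cX_\eps}&=\sup\,(r/\eps)^{1/2}\rho^a\left(|h|+r\rho|\nabla h|+r^2\rho^2|\nabla^2h|_\alpha\right),\\
\|f\|_{\cY_\eps}&=\sup\,(r/\eps)^{1/2}r^2\rho^{a+3}|f|_\alpha.
\end{split}
\end{equation}

We compare $g_{\mathrm{in}}$ with the Ricci-flat product $\eps^2g_\cS+|dx'|^2$ on $\cS\times\R^2$. An invariant tensor on the bundle has the form $h'+w\gamma_2$, where $h'$ is a static $G$-invariant tensor on the fibre, extended by zero on horizontal vectors, and $w$ is a static $G$-invariant function. We identify it with $h'+w|dx'|^2$. Near any point of $\mathbb{CP}^1$ there are coordinates $x'$ and a trivialization in which $\sigma=d\psi+O(|x'|)$ and $\gamma_2=|dx'|^2+O(|x'|^2)$. On balls of radius comparable to $r$ centred over $x'=0$, the identification therefore changes the metric and all invariant tensors by a relative error $O(r)$. By invariance it suffices to consider such balls. Consequently,
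\begin{equation}\label{product}
\Ric(g_{\mathrm{in}})=O(r^{-1}),
\end{equation}
and on the region $r\leq r_1$ the Lichnerowicz Laplacians of the two metrics differ by an operator of norm at most $Cr_1$ from $\cX_\eps$ to $\cY_\eps$.

\begin{lemma}\label{error2}
The tensor $E=\Ric(g)-\Lambda g$ satisfies
$$\|E\|_{\cY_\eps}\leq C\eps^{1/4}+C\eps^{-1/2}\|\Ric(\bar g)-\Lambda\bar g\|_\cY.$$
\end{lemma}
\begin{proof}
For $r\geq2\eps$ in the tubes we have
\begin{equation}\label{difference}
g_{\mathrm{in}}-\bar g=O\left(r^2+(\eps/r)^{d-1}\right).
\end{equation}
This is $O(\eps)$ where $d\chi\neq0$. Together with \eqref{product}, it gives $E=O(r^{-1})$ for $r\leq2\sqrt\eps$, which contributes at most $C\eps^{1/4}$. Elsewhere $g=\bar g$.
\end{proof}

\subsection{The uniform estimate}
\begin{proposition}\label{inverse}
For all large $k$ and $R$, the operator $L$ of $(M,g)$ is invertible on $K_N$-invariant tensors, and $\|L^{-1}f\|_{\cX_\eps}\leq C\|f\|_{\cY_\eps}$.
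\end{proposition}
\begin{proof}
We construct right inverses on the two pieces and patch them together.

\emph{The outer piece.} Consider $(X\setminus\Sigma,\bar g)$ with the norms \eqref{norms}. The parameter $\eps$ enters both norms only through a common factor, which we ignore. Since $\Sigma$ has codimension $d+1\geq4$, for $\tau\in\{\frac12,1\}$ we have
$$-\Delta r^{-\tau}=\tau(d-1-\tau)r^{-\tau-2}+O(r^{-\tau}).$$
If $r_0$ is small, these functions are barriers for $L$ in the tubes, by Kato's inequality. Given $f\in\cY_\eps$, solve the Dirichlet problems for $Lh_1=f$ on $\{r_1<r<r_0\}$ and let $r_1\to0$. The barrier with $\tau=\frac12$ gives a solution on the punctured tubes with $|h_1|\leq Cr^{-1/2}\|f\|$ that vanishes at $r=r_0$. The barrier with $\tau=1$ shows that it is unique, hence linear in $f$ and invariant. Schauder estimates at scale $r$ bound its derivatives.

Let $\chi_0$ be a fixed cutoff that equals $1$ for $r\leq r_0/2$ and $0$ for $r\geq3r_0/4$. Then $f-L(\chi_0h_1)$ vanishes for $r\leq r_0/2$, so it is bounded in $\cY$. Proposition \ref{outer} gives $h_2$, bounded in $\cX$, with $Lh_2=f-L(\chi_0h_1)$. Thus $P_{\mathrm{out}}f=\chi_0h_1+h_2$ defines a uniformly bounded right inverse.

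\emph{The inner piece.} On $\cS\times\R^2$, the Lichnerowicz Laplacian acts on $h'+w|dx'|^2$ by $L$ on $h'$ and by $-\Delta$ on $w$. Proposition \ref{schw} and scaling give an inverse $P_{\mathrm{in}}$, uniformly bounded in the norms \eqref{norms}. We apply it in each of the $N$ tubes.

\emph{Patching.} Choose functions $\chi_{\mathrm{in}}$ and $\chi_{\mathrm{out}}$ of $r$ such that
\begin{itemize}
\item $\chi_{\mathrm{in}}=1$ for $r\leq2\sqrt\eps$, and $\chi_{\mathrm{in}}=0$ for $r\geq\eps^{1/4}$;
\item $\chi_{\mathrm{out}}=0$ for $r\leq\eps^{3/4}$, and $\chi_{\mathrm{out}}=1$ for $r\geq\sqrt\eps$;
\item their derivatives of positive order with respect to $\log r$ are $O(|\log\eps|^{-1})$.
\end{itemize}
Put
$$Pf=\chi_{\mathrm{in}}P_{\mathrm{in}}(\chi f)+\chi_{\mathrm{out}}P_{\mathrm{out}}\big((1-\chi)f\big).$$
Then $P$ is uniformly bounded, and $LPf-f$ is supported in the tubes, where $\rho=1$. It consists of two kinds of terms. The commutators with the cutoffs have norm at most $C|\log\eps|^{-1}\|f\|_{\cY_\eps}$. The differences between $L$ and the two model operators, on the supports of the respective cutoffs, contribute at most $C\eps^{1/4}\|f\|_{\cY_\eps}$. This follows from \eqref{difference} and the comparison with the product metric.

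For large $k$ we get $\|LP-1\|\leq\frac12$, so $L$ has a uniformly bounded right inverse. Since $M$ is closed and $L$ is self-adjoint and elliptic, this right inverse is the inverse.
\end{proof}

\subsection{Proof of Theorem \ref{closed}}
We solve the Einstein equation in the Bianchi gauge \cite{Biq}. By \eqref{ricprime},
\begin{equation}\label{gauged}
\Ric(g+h)-\Lambda(g+h)+\delta^*_{g+h}\beta_g(h)=E+\tfrac12Lh+Q(h).
\end{equation}
Here $Q(h)$ is a sum of contractions of $h\otimes\nabla^2h$ and $\nabla h\otimes\nabla h$, with coefficients depending smoothly on $h$. Such products are bounded by multiples of
$$(\eps/r)\,r^{-2}\rho^{-2a-2}\leq(\eps/r)^{1/2}r^{-2}\rho^{-a-3},$$
since $r\geq\eps$ and $a\geq1$. Hence, on a fixed small ball of $\cX_\eps$,
$$\|Q(h_1)-Q(h_2)\|_{\cY_\eps}\leq C\left(\|h_1\|_{\cX_\eps}+\|h_2\|_{\cX_\eps}\right)\|h_1-h_2\|_{\cX_\eps}.$$

By Lemmas \ref{error1} and \ref{error2}, we can make $\|E\|_{\cY_\eps}$ smaller than any given constant by \emph{first fixing $k$} and then taking any sufficiently large $R$ satisfying \eqref{phase}. By Proposition \ref{inverse}, the map $h\mapsto-2L^{-1}(E+Q(h))$ is then a contraction on a small ball of invariant tensors. Its fixed point satisfies $\|h\|_{\cX_\eps}\leq C\|E\|_{\cY_\eps}$ and makes \eqref{gauged} vanish. It is smooth by elliptic regularity.

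It remains to show that $\hat g=g+h$ is Einstein. Put $S=\Ric(\hat g)-\Lambda\hat g$, and let $W$ be the $\hat g$-dual of $\beta_g(h)$. The equation we have solved says $\Lie_W\hat g=-2S$. The contracted Bianchi identity gives $\beta_{\hat g}(S)=0$. Applying \eqref{ricprime} at $\hat g$ to the variation $\Lie_W\hat g$, we get $\Lie_W\Ric(\hat g)=-\Delta_L^{\hat g}S$. Since $\Lie_W\Ric(\hat g)=\Lie_WS-2\Lambda S$, this is
$$LS=\big(\Delta_L^g-\Delta_L^{\hat g}\big)S-\Lie_WS.$$
The right-hand side is a sum of contractions of
$$h\otimes\nabla^2S,\qquad\nabla h\otimes\nabla S,\qquad\nabla^2h\otimes S,\qquad\nabla h\otimes\nabla h\otimes S,\qquad\mathrm{Rm}\otimes h\otimes S,$$
with coefficients depending smoothly on $h$. These are estimated in the same way as $Q$. Proposition \ref{inverse} gives
$$\|S\|_{\cX_\eps}\leq C\|h\|_{\cX_\eps}\|S\|_{\cX_\eps}.$$
The norm of $S$ is finite because $M$ is closed. As $h$ is small, $S=0$.

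The metric $R^{-2}\hat g$ is therefore Einstein with constant $n-1$. On the region $t\geq R$ it is at least $\frac12R^{-2}\bar g$, and $R^{-2}\bar g$ converges to $g_Z$ there. So its volume is at least $v=1/(Ck)$, independently of $R$. By Lemma \ref{topology}, $M$ is simply connected and $b_2(M)=\lceil2\pi R/\ell\rceil\to\infty$. \qed

\section{Ricci-flat Limit and Holonomy}\label{limit}
We keep $k$ fixed and let $R\to\infty$, without rescaling.

\begin{proof}[Proof of Theorem \ref{open}]
Take base points in one of the tubes. The spacing $2\pi R/N$ tends to $\ell$. So the pointed manifolds $(M,g)$ converge smoothly to a complete manifold $(M_\infty,g_\infty)$ of bounded geometry, obtained from $(B/\Z_k)\times\R$ by the same surgery at every $y\in\ell\Z$. The proof of Lemma \ref{topology} shows that $M_\infty$ is simply connected and that $b_2(M_\infty)=\infty$.

The corrections $h$ are uniformly small in $\cX_\eps$. A subsequence converges in $C^2_{\mathrm{loc}}$ to a tensor $h_\infty$ with the same bound. Since $\Lambda\to0$, the metric $\hat g_\infty=g_\infty+h_\infty$ is Ricci-flat. It is smooth because it solves the elliptic equation \eqref{gauged} with $\Lambda=0$. It is complete with bounded curvature because $h_\infty$ is small in $C^2$.

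The Bishop--Gromov inequality for the closed manifolds $(M,\hat g)$ gives $\Vol\,B(x,s)\geq v's^n$ for all $s\leq R$, with $v'>0$ independent of $R$. This passes to the limit and gives Euclidean volume growth.

Finally, let $\mathfrak h\subset\mathfrak{so}(n)$ be the holonomy algebra of $\hat g_\infty$. By \eqref{tail} and \eqref{norms}, rescaled neighbourhoods of points with $t\to\infty$ converge in $C^2$ to an open subset of $\mathcal C\times\R$. The conjugacy class of $\mathfrak h$ is compact, and curvature and parallel transport are continuous under $C^2$ convergence. By the Ambrose--Singer theorem, a conjugate of $\mathfrak h$ contains the local holonomy algebra of $\mathcal C\times\R$.

The curvature operator of $\mathcal C$ is invertible on the $2$-vectors tangent to the link, so this local holonomy algebra contains $\mathfrak{so}(m)$. The field $\partial_t$ is not parallel and $\mathfrak{so}(m)$ is maximal in $\mathfrak{so}(m+1)$, so the algebra equals $\mathfrak{so}(m+1)=\mathfrak{so}(n-1)$. By maximality again, $\mathfrak h$ is $\mathfrak{so}(n-1)$ or $\mathfrak{so}(n)$.

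In the first case, the de Rham theorem splits $M_\infty$ as the product of an irreducible manifold and a line. The Hopf circle acts isometrically on $M_\infty$, and it must act trivially on the line. Every component of its fixed set would then be non-compact. But these components are the submanifolds $\{r=\eps\}\cong\Sp^d\times\Sp^2$. Hence the holonomy group is $SO(n)$.
\end{proof}

\end{document}
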